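\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[english]{babel}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newcommand{\F}{\mathbb F_p}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{On sumsets with many summands in the group of $p$-th powers modulo $p^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be the group of $p$-th powers in $(\mathbb Z/p^2\mathbb Z)^*$. We prove a Hanson--Petridis inequality for $\Gamma$ with arbitrarily many summands: if $A_1+\dots+A_r$ lies in a coset of $\Gamma$, then $|A_1|\cdots|A_r|\leq 42^{r(r+1)}p$. In particular, the smallest summand has size $O_r(p^{1/r})$. We deduce the analogue of Vinogradov's conjecture on gaps between non-residues for every character of conductor $p^m$ with $m\geq 2$: for large $p$, such a character takes two different non-zero values on any $\exp(4\sqrt{\log p})$ consecutive integers. The proof is an iterated form of Stepanov's method, in which each step divides the degree of an auxiliary function by roughly the size of a new summand.
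\end{abstract}

\section{Introduction and main results}

Multiplicative subgroups are expected to contain very little additive structure. One form of this expectation is S\'ark\"ozy's conjecture that the quadratic residues modulo $p$ are not a non-trivial sumset. It was proved by Kalmynin \cite{Kal}, and Rudnev and Tyrrell \cite{RuTy} then classified the additive decompositions of all proper subgroups of $\F^*$. Behind these results stands a harder question: how large can a sumset be if it is merely \emph{contained} in a subgroup? Hanson and Petridis \cite{HaPe} proved that
\begin{equation}
\label{hp}
|A||B|\leq |G|
\end{equation}
whenever $A+B$ lies in a proper subgroup $G$ of $\F^*$, and Cochrane \cite{Coc} recently obtained $\min(|A|,|B|)<10|G|^{2/5}$. The conjectured bound for the smaller summand is $p^{o(1)}$. A weaker form of this conjecture asks for an exponent that tends to zero as the number of summands grows. An interval is a sum of many shorter intervals, so this form already contains Vinogradov's conjecture that runs of consecutive residues have length $p^{o(1)}$.

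We prove the many-summand form for the modulus $p^2$. Throughout, $p$ is an odd prime. For an integer $z$ not divisible by $p$, the Fermat quotient is
\[
q_p(z)=\frac{z^{p-1}-1}{p}\bmod p.
\]
It defines a homomorphism from $(\mathbb Z/p^2\mathbb Z)^*$ onto the additive group of $\F$. Its kernel $\Gamma$, often called Heilbronn's subgroup, has order $p-1$. It consists of the $p$-th powers, or equivalently of the roots of unity of order prime to $p$.

\begin{theorem}[Hanson--Petridis inequality with many summands]
\label{main}
Let $r\geq 1$, and let $A_1,\dots,A_r$ be non-empty subsets of $\mathbb Z/p^2\mathbb Z$. If $A_1+\dots+A_r$ is contained in a coset of $\Gamma$, then
\[
|A_1||A_2|\cdots|A_r|\leq 42^{r(r+1)}p.
\]
\end{theorem}

For fixed $r$ this is optimal up to the constant, since one summand can be $\Gamma$ and the others $\{0\}$. The bound would be obvious if all the sums $a_1+\dots+a_r$ were distinct. As with \eqref{hp}, the point is that no such assumption is made. For example, the summands may be copies of one progression.

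\begin{corollary}
\label{cube}
Let $p$ be sufficiently large, and let $b_1,\dots,b_H$ be non-zero residues modulo $p^2$, not necessarily distinct. If the Hilbert cube $a+\{0,b_1\}+\dots+\{0,b_H\}$ lies in a coset of $\Gamma$, then $H<\exp(4\sqrt{\log p})$.
\end{corollary}
\begin{proof}
Put
\begin{equation}
\label{rn}
r=\left\lceil\sqrt{\log p/\log 42}\,\right\rceil,\qquad n=\lfloor 42^{r+1}p^{1/r}\rfloor+1.
\end{equation}
Since $2\sqrt{\log 42}<4$, we have $rn\leq\exp(4\sqrt{\log p})\leq p$ for large $p$. Distinct elements of a coset of $\Gamma$ are incongruent modulo $p$, so no $b_i$ is divisible by $p$. If $H\geq rn$, the cube is a sum of $r$ cubes of dimension at least $n$. Each of them has at least $n$ elements by the Cauchy--Davenport theorem, and this contradicts Theorem \ref{main}.
\end{proof}

Our second result is the analogue of Vinogradov's conjecture for conductors that are higher powers of a prime.

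\begin{theorem}[Characters on short intervals]
\label{gaps}
Let $\chi$ be a primitive Dirichlet character modulo $p^m$, where $m\geq 2$. If $p$ exceeds an absolute constant, then $\chi$ takes at least two different non-zero values on any $H\geq\exp(4\sqrt{\log p})$ consecutive integers.

Moreover, for every $\varepsilon>0$ there is $c(\varepsilon)>0$ with the following property. If $p>p_0(\varepsilon)$ and $H\geq p^\varepsilon$, then $\chi$ takes each non-zero value at most $(1-c(\varepsilon))H$ times on any $H$ consecutive integers.
\end{theorem}

For the interval starting at $1$ one can use products of small primes. In this way Lenstra \cite{Len} found $z\leq 4(\log p)^2$ with $q_p(z)\neq0$, and Bourgain, Ford, Konyagin and Shparlinski \cite{BFKS} lowered the bound to $(\log p)^{463/252+o(1)}$. These arguments do not apply to shifted intervals. There, Burgess's estimate \cite{Bur} for the modulus $p^2$ covers $H\geq p^{1/2+\varepsilon}$, with the stronger conclusion that the Fermat quotients are equidistributed (see also \cite{HB}). All earlier bounds known to us that hold for every $p$ and every interval are fixed powers of $p$.

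The method also excludes linear relations between neighbouring Fermat quotients.

\begin{theorem}[Linear complexity]
\label{linear}
Let $0<\varepsilon\leq1$ and $p>p_0(\varepsilon)$. Let $\lambda_1,\dots,\lambda_d\in\F$ be not all zero. Suppose that
\[
\lambda_1q_p(z+1)+\dots+\lambda_dq_p(z+d)
\]
is constant, wherever it is defined, as $z$ runs over at least $p^\varepsilon$ consecutive integers. Then $d>p^{\varepsilon^2/20}$.
\end{theorem}

For segments of length greater than $p$, lower bounds of this kind were given by Ostafe and Shparlinski \cite{OsSh}.

We should say what is not proved here. Our argument uses the modulus $p^2$ in an essential way and gives no new bound for subgroups of $\F^*$. It also does not reach the exponent $o(1)$ with only two summands.

Stepanov's method was applied to $\Gamma$ by Heath-Brown \cite{HB} and by Heath-Brown and Konyagin \cite{HBK}. We start from the same fact as they do: Fermat quotients are governed by a polynomial of large degree whose derivative is essentially a rational function of small degree. The new ingredient is an operation that preserves this property and divides the degree by roughly the size of one summand, so that it can be repeated. To make this possible, we replace the vanishing of an auxiliary function by the smallness of a certain rank.

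Several ideas in this construction have precedents. The use of a whole space of polynomial multipliers was suggested by Cochrane's paper \cite{Coc}. Lemma \ref{wronski} is the Wronskian argument of Guruswami and Kopparty \cite{GuKo}, which is also used in \cite{Coc}. Lemma \ref{small} is a form of Kronecker's theorem on Hankel matrices of rational functions. Eliminating functions that are each simple in one variable is a familiar device in multiparty communication complexity \cite{BNS}.

Section 2 introduces the rank, and Section 3 constructs the auxiliary functions. In Section 4 we prove a robust generalization of Theorem \ref{main}, from which Theorems \ref{gaps} and \ref{linear} are derived in Section 5.

\section{Jet algebras and the rank function}

Fix an integer $d\geq1$ and put $e=d+1$.

Let $R$ be a finite-dimensional commutative $\F$-algebra. We write $R(x)=R\otimes\F(x)$. Monic polynomials in $R[x]$ are invertible in $R(x)$, so this is the ring of fractions with monic denominators. It is closed under differentiation and under the shifts $x\mapsto x+y$ with $y\in R$. We write $\phi=O(x^\nu)$ if the expansion of $\phi$ in $R((x^{-1}))$ contains no power of $x$ higher than $x^\nu$. If $\xi\in R$ satisfies $\xi^t=0$ with $t\leq p$, then Taylor's formula
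\begin{equation}
\label{taylor}
\phi(x+\xi)=\sum_{l=0}^{t-1}\frac{\xi^l}{l!}\phi^{(l)}(x)
\end{equation}
holds for all $\phi\in R(x)$. Indeed, both sides define endomorphisms of the $R$-algebra $R(x)$, and they agree on $x$.

\begin{definition}[Jet algebra]
Let $A\subseteq\F$ have size $n\geq7e$, and let $m$ be an integer with $n/2\leq m\leq p-e$. Put $t=\lceil 6em/n\rceil$. The \textbf{jet algebra} of the pair $(A,m)$ is
\[
R=\F[Y]\Big/\Big(\prod_{a\in A}(Y-a)^t\Big)=\prod_{a\in A}\F[Y]/\big((Y-a)^t\big).
\]
Let $Z\in R$ be the element whose component at $a$ is the constant $a$, and let $\xi=Z-Y$. We define two subspaces of $R$:
\[
L=\operatorname{span}\{Y^i:0\leq i<m\},\qquad
M=\operatorname{span}\{Y^iZ^l:0\leq i<m+e,\ 0\leq l\leq d\}.
\]
\end{definition}

Since $7e\leq n\leq2m\leq em$, the parameters satisfy
\begin{equation}
\label{params}
6em\leq nt\leq7em,\qquad 3e\leq t\leq m<p.
\end{equation}
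Hence $\dim R=nt$ and $\dim L=m$. Also $\xi^t=0$, and therefore $Y^p=Z^p=Z$.

\begin{lemma}[Wronskian bound]
\label{wronski}
The map $L\to R/M$ given by $u\mapsto\xi^eu$ is injective.
\end{lemma}
\begin{proof}
Suppose that $\xi^eu\in M$ for a non-zero polynomial $u$ of degree less than $m$. Then some polynomial
\[
F(Y,Z)=(Z-Y)^eu(Y)-\sum_{l=0}^dZ^lu_l(Y),\qquad \deg u_l<m+e,
\]
vanishes in $R$. This means that $(Y-a)^t$ divides $F(Y,a)$ for every $a\in A$. As a polynomial in two independent variables, $F$ has degree exactly $e$ in $Z$. Thus $F(Y,a)\neq0$ for all but at most $e$ values of $a$.

The coefficients of the powers of $Z$ in $F$ span a subspace of $\F[Y]$ of dimension $b$, where $1\leq b\leq e+1$. Choose a basis of this subspace with distinct degrees, and let $W$ be its Wronskian. These degrees are less than $m+e\leq p$, so their Vandermonde determinant is non-zero in $\F$. Up to a non-zero factor, this determinant is the top coefficient of $W$. Hence $W\neq0$, and $\deg W<(e+1)(m+e)$.

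If $F(Y,a)\neq0$, we can pass to a basis containing $F(Y,a)$, which multiplies $W$ by a non-zero constant. It follows that $(Y-a)^{t-e}$ divides $W$. Consequently,
\[
(n-e)(t-e)<(e+1)(m+e)\leq\tfrac94em.
\]
However, \eqref{params} gives $(n-e)(t-e)\geq\frac67\cdot\frac23\,nt>3em$, a contradiction.
\end{proof}

Now take $k\geq1$ jet algebras $R_1,\dots,R_k$, and mark all the objects attached to $R_j$ with the index $j$. Put
\[
\cR=R_1\otimes\dots\otimes R_k,\qquad N=\dim\cR=\prod_{j=1}^kn_jt_j.
\]
This algebra is a direct product of local algebras of equal dimension, indexed by $A_1\times\dots\times A_k$. We regard each $R_j$ as a subalgebra of $\cR$, and denote by $\cR_{(j)}$ the subalgebra generated by all $R_i$ with $i\neq j$. Its dimension is $N/(n_jt_j)$. Finally, set
\[
\cL=L_1\otimes\dots\otimes L_k,\qquad \cM=\sum_{j=1}^kM_j\otimes\cR_{(j)},
\]
so that $\cR/\cM=\bigotimes_j(R_j/M_j)$.

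\begin{definition}[Rank]
Let $I$ be an ideal of $\cR$ and let $w\in\cR/I$. The \textbf{rank} $\rk_I(w)$ is the rank of the linear map
\[
\cL\to\cR/(\cM+I),\qquad u\mapsto wu.
\]
\end{definition}

Clearly $\rk_I(w\pm w')\leq\rk_I(w)+\rk_I(w')$. The ideal $I$ will be used to discard exceptional sums. For Theorem \ref{main} alone one can take $I=0$.

The next lemma says that an element has small rank if it has small degree in \emph{one} of the variables, however it depends on the others.

\begin{lemma}[Small degree in one variable]
\label{small}
Let $w\in\cR/I$ and $1\leq j\leq k$.

\emph{(i)} Suppose that $V(Y_j)w=U(Y_j,Z_j)$ in $\cR/I$, where $V\in\cR_{(j)}[Y]$ is monic of degree $D$, and $U\in\cR_{(j)}[Y,Z]$ has degree at most $D+e$ in $Y$ and at most $d$ in $Z$. Then
\[
\rk_I(w)\leq\frac{DN}{n_jt_j}.
\]

\emph{(ii)} If $m_j=p-e$ and $w$ is a polynomial in $Y_j$ of degree at most $dp$ with coefficients in $\cR_{(j)}$, then $\rk_I(w)=0$.
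\end{lemma}
\begin{proof}
Every $u\in\cL$ is a polynomial in $Y_j$ of degree less than $m_j$ with coefficients in $\cR_{(j)}$.

In case (i), divide with remainder: $u=Vv+u_0$, where $\deg v<m_j-D$ and $\deg u_0<D$. Then $wu=Uv+wu_0$ modulo $I$, and $Uv\in M_j\otimes\cR_{(j)}\subseteq\cM$. The remainders $u_0$ lie in a space of dimension at most $D\dim\cR_{(j)}$, which gives the bound.

In case (ii), the identity $Z_j=Y_j^p$ shows that $M_j$ contains every polynomial in $Y_j$ of degree less than $ep$. The degree of $wu$ is less than $dp+p=ep$, so $wu\in\cM+I$.
\end{proof}

In Stepanov's method one compares the number of zeros of a polynomial with its degree. The following lemma is the corresponding statement for the rank.

\begin{lemma}[Counting points of small rank]
\label{count}
Let $P=U/V$, where $U,V\in\cR[x]$ have degree at most $D$ and $V$ is monic. Suppose that
\begin{equation}
\label{lead}
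P^{(e)}(x)=\gamma\,(\xi_1\cdots\xi_k)^ex^{-\nu}+O(x^{-\nu-1})
\end{equation}
for some $\gamma\in\F^*$ and some integer $\nu$. Let $0<\eta\leq(7e)^{-k-1}$. Then there are at most $D/\eta$ elements $a\in\F$ for which some ideal $I$ satisfies
\[
\dim I\leq2\eta N,\qquad V(a)\text{ is invertible in }\cR/I,\qquad \rk_I(P(a))\leq\eta N.
\]
\end{lemma}
\begin{proof}
Let $X(x)$ be the matrix over $\F(x)$ of multiplication by $P(x)$, viewed as a map from $\cL$ to $\cR/\cM$, and let $\rho$ be its rank. By \eqref{lead} and Lemma \ref{wronski}, the leading coefficient of $X^{(e)}$ at infinity is a non-zero multiple of a tensor product of injective maps. Hence $X^{(e)}$ has rank $\dim\cL$. On the other hand, we can write $X=X_1X_2$ with inner dimension $\rho$, and then Leibniz's rule bounds the rank of $X^{(e)}$ by $(e+1)\rho$. Using \eqref{params}, we get
\[
\rho\geq\frac{\dim\cL}{e+1}\geq\frac{N}{(e+1)(7e)^k}\geq4\eta N.
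\]

Next, consider the map
\[
\Theta(x):\cL\oplus\cM\to\cR,\qquad(u,v)\mapsto U(x)u+V(x)v.
\]
Its matrix has polynomial entries of degree at most $D$. Over $\F(x)$ its image is $V\cdot(P\cL+\cM)$, so its rank is $\dim\cM+\rho\leq N$. Fix a non-zero minor of this size. It is a polynomial of degree at most $DN$.

Let $a$ and $I$ be as in the statement. Modulo $I$, the image of $\Theta(a)$ is $V(a)(P(a)\cL+\cM)$. Therefore
\[
\operatorname{rank}\Theta(a)\leq\dim\cM+\rk_I(P(a))+\dim I\leq\dim\cM+3\eta N.
\]
The chosen square submatrix thus has corank at least $\eta N$ at $x=a$. Its determinant vanishes there to order at least $\eta N$, and the lemma follows.
\end{proof}

\section{Fermat quotients and Taylor remainders}

From now on, $f_1,\dots,f_s\in\mathbb Z[x]$ are polynomials that are non-zero modulo $p$, and their product $f$ has degree $d$. Given $\lambda_1,\dots,\lambda_s\in\F$, we put
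\[
Q(z)=\sum_{i=1}^s\lambda_iq_p(f_i(z)),\qquad
\theta=\sum_{i=1}^s\lambda_i\frac{f_i'}{f_i}\in\F(x),\qquad h=f\theta\in\F[x].
\]
The value $Q(z)$ is defined for all integers $z$ with $p\nmid f(z)$, and $\deg h<d$. We always assume that $\theta\neq0$. Theorems \ref{main} and \ref{gaps} need only the case $f(x)=x$, $Q=q_p$.

In this section $A_1,\dots,A_k$ are sets of integers, each with pairwise incongruent elements modulo $p$, and $R_j$ is the jet algebra of $(A_j\bmod p,\,m_j)$. We assume that
\begin{equation}
\label{assume}
m_1=p-e,\qquad p>(d+k)e.
\end{equation}

Let $E_0\in\F[x]$ be the monic polynomial proportional to $f\bmod p$. For $l\geq0$ define
\[
\theta_l=\sum_{i=1}^l\binom lif^{(l-i)}\theta^{(i-1)}\in\F(x).
\]
Informally, this is the rational part of the $l$-th derivative of $f\int\theta$. The definition shows that $E_0^l\theta_l$ is a polynomial, that $\theta_l=O(x^{d-l})$, and that
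\begin{equation}
\label{rec}
\theta_0=0,\qquad\theta_{l+1}=\theta_l'+f^{(l)}\theta.
\end{equation}
Put $\psi_0=\theta_e$. Since $f^{(e)}=0$, we have $\theta_l=\psi_0^{(l-e)}$ for all $l\geq e$.

\begin{lemma}
\label{nonzero}
There are $\gamma_0\in\F^*$ and an integer $1\leq\nu_0\leq de$ such that $\psi_0=\gamma_0x^{-\nu_0}+O(x^{-\nu_0-1})$.
\end{lemma}
\begin{proof}
We know that $\psi_0=O(x^{-1})$ and that $E_0^e\psi_0$ is a polynomial, so it suffices to show that $\psi_0\neq0$. The function $\theta$ is non-zero, vanishes at infinity and has only simple poles. Let $\alpha\in\overline{\mathbb F}_p$ be one of them, and let $b\leq d<p$ be the multiplicity of $\alpha$ as a root of $f$. For $l<b$ the function $f^{(l)}\theta$ is regular at $\alpha$, so $\theta_b$ is regular there by \eqref{rec}. Since $f^{(b)}(\alpha)\neq0$, the function $\theta_{b+1}$ has a simple pole at $\alpha$. Each further step of \eqref{rec} up to $\theta_e$ raises the order of this pole by exactly one. Thus $\theta_e$ has a pole of order $e-b\geq1$.
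\end{proof}

For $\phi\in\cR(x)$ and $1\leq j\leq k$, consider the Taylor remainder
\begin{equation}
\label{T}
\mathcal T_j\phi(x)=\phi(x+Z_j)-\sum_{l=0}^d\frac{\xi_j^l}{l!}\phi^{(l)}(x+Y_j)
=\sum_{l=e}^{t_j-1}\frac{\xi_j^l}{l!}\phi^{(l)}(x+Y_j).
\end{equation}
The two expressions agree by \eqref{taylor}, and we will need both. The first will show that $\mathcal T_j$ hardly increases the rank. The second shows that $\mathcal T_j\phi$ depends only on $\phi^{(e)}$, whose degree may be far smaller than that of $\phi$.

For an integer $a$, write $\delta(a)=(a^p-a)/p$. Let $\Delta_j\in R_j$ be the element whose component at $a\in A_j$ is the constant $\delta(a)\bmod p$. Put also
\[
\omega=\sum_{l=1}^{t_1-1}\frac{(-1)^{l-1}}{l}\xi_1^lY_1^{p-l}\in R_1.
\]

\begin{definition}[Auxiliary functions]
We set
\[
P_1(x)=(\Delta_1-\omega)h(x+Z_1)+\sum_{l=e}^{t_1-1}\frac{\xi_1^l}{l!}\theta_l(x+Y_1)
\]
and $P_j=\mathcal T_jP_{j-1}$ for $2\leq j\leq k$. For $1\leq j\leq k$ we also define the monic polynomials
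\[
E_j(x)=E_{j-1}(x+Z_j)E_{j-1}(x+Y_j),\qquad V_j(x)=E_{j-1}(x+Y_j)^{je+t_j}.
\]
\end{definition}

The coefficients of $P_j$, $E_j$ and $V_j$ lie in $R_1\otimes\dots\otimes R_j$. The main feature of the next lemma is that the degree bound for $P_j$ involves only $t_j$, and not $t_1,\dots,t_{j-1}$.

\begin{lemma}[Degrees of the auxiliary functions]
\label{degrees}
For $1\leq j\leq k$ and $0\leq i\leq d$, the function $V_jP_j^{(i)}$ is a polynomial of degree at most $\deg V_j+d-i$. Furthermore,
\[
\deg V_j+d\leq3^jdt_j,
\]
and $P_k$ satisfies \eqref{lead}.
\end{lemma}
\begin{proof}
Put $\psi_j=\mathcal T_j\psi_{j-1}$. Since $\deg h<e$, the second expression in \eqref{T} gives $P_1^{(e)}=\psi_1$. The operators $\mathcal T_j$ commute with differentiation, so $P_j^{(e)}=\psi_j$ for all $j$. By induction, the first expression in \eqref{T} shows that $\psi_j=O(x^{-1})$ and that $E_j^{(j+1)e}\psi_j$ is a polynomial.

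Apart from the polynomial term present for $j=1$, we have
\[
P_j(x)=\sum_{l=e}^{t_j-1}\frac{\xi_j^l}{l!}\psi_{j-1}^{(l-e)}(x+Y_j).
\]
For $i\leq d$, the function $P_j^{(i)}$ therefore involves only derivatives of $\psi_{j-1}$ of order less than $t_j$, and $V_j$ clears their denominators. Also $P_j=O(x^d)$, whence $P_j^{(i)}=O(x^{d-i})$. This proves the first assertion.

Next, $\deg E_{j-1}\leq2^{j-1}d$ and $t_j\geq3e$, so
\[
\deg V_j\leq2^{j-1}\left(1+\frac j3\right)dt_j\leq\frac12\,3^jdt_j.
\]
This gives the second assertion.

Finally, in the second expression in \eqref{T} only the term $l=e$ contributes to the highest power of $x$. By Lemma \ref{nonzero}, the function $\psi_k$ has the form \eqref{lead} with $\nu=\nu_0+ke$ and
\[
\gamma=(-1)^{ke}\gamma_0\,\frac{\nu_0(\nu_0+1)\cdots(\nu_0+ke-1)}{(e!)^k}.
\]
This is non-zero because $\nu_0+ke\leq(d+k)e<p$.
\end{proof}

We now connect the auxiliary functions with the values of $Q$.

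\begin{lemma}[Rank of the last auxiliary function]
\label{special}
Let $a_0\in\mathbb Z$ and $c\in\F$. Let $I\subseteq\cR$ be the ideal formed by the local factors with indices $(a_1,\dots,a_k)$ for which $Q(a_0+a_1+\dots+a_k)$ is undefined or different from $c$. Then $V_k(a_0)$ is invertible in $\cR/I$, and
\[
\rk_I(P_k(a_0))\leq N\left(\frac{d^2}{n_1t_1}+\sum_{j=2}^k\frac{3^{j-1}dt_{j-1}}{n_jt_j}\right).
\]
\end{lemma}
\begin{proof}
We work in $\cR/I$. Put $\sigma_j=a_0+Z_{j+1}+\dots+Z_k$ for $0\leq j\leq k$, and write
\[
z=\sigma_0=\sigma_1+Z_1,\qquad y=\sigma_1+Y_1=z-\xi_1.
\]
By the choice of $I$, the element $E_0(z)$ is invertible. Every denominator that occurs below, including $V_k(a_0)$, is a product of elements $E_0(z+\zeta)$ with $\zeta$ nilpotent. All these denominators are therefore invertible.

We first estimate the rank of $P_1(\sigma_1)$. Take indeterminates $x_0,\dots,x_k$, and let $S=\sum_jx_j$ and $S_p=\sum_jx_j^p$. The polynomials
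\[
G_i=\frac{f_i(S)^p-f_i(S_p)}{p}
\]
have integer coefficients. Hence we can define
\[
G=\sum_{i=1}^s\lambda_i\,\frac{f}{f_i}(S_p)\,G_i\in\F[x_0,\dots,x_k],
\]
a polynomial of degree at most $dp$. At an integer point $(a_0,\dots,a_k)$ we have $S_p=S+p\sum_j\delta(a_j)$. If $p\nmid f(S)$, then at this point
\[
G_i\equiv f_i(S)\,q_p(f_i(S))-f_i'(S)\sum_{j=0}^k\delta(a_j)\pmod p.
\]
Applying this in each local factor of $\cR/I$, we obtain
\begin{equation}
\label{value}
G(a_0,Z_1,Z_2,\dots,Z_k)=cf(z)-\big(\delta(a_0)+\Delta_1+\dots+\Delta_k\big)h(z).
\end{equation}

We compute the left-hand side in a second way. Differentiating $G_i$ over $\mathbb Z$ and using $f_i(S)^p\equiv f_i(S_p)\pmod p$, we find that
\[
\frac{\partial G}{\partial x_1}=f(S_p)\theta(S)-x_1^{p-1}h(S_p).
\]
Under further differentiation, $f(S_p)$ and $h(S_p)$ behave as constants. At the point $(a_0,Y_1,Z_2,\dots,Z_k)$ we have $S=y$ and $S_p=z$. Write $G^*$ for the value of $G$ at this point. Taylor's formula in the variable $x_1$ gives
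\begin{align*}
G(a_0,Z_1,Z_2,\dots,Z_k)&=G^*+f(z)\sum_{i=1}^{t_1-1}\frac{\xi_1^i}{i!}\theta^{(i-1)}(y)-\omega h(z)\\
&=G^*+\sum_{l=1}^{t_1-1}\frac{\xi_1^l}{l!}\theta_l(y)-\omega h(z),
\end{align*}
where in the second line we expanded $f(z)=f(y+\xi_1)$. Comparison with \eqref{value} yields
\[
P_1(\sigma_1)=\Big(cf(z)-\big(\delta(a_0)+\Delta_2+\dots+\Delta_k\big)h(z)-G^*\Big)
-\sum_{l=1}^d\frac{(Z_1-Y_1)^l}{l!}\theta_l(\sigma_1+Y_1).
\]
Since $z=\sigma_1+Y_1^p$, the expression in the large brackets is a polynomial in $Y_1$ of degree at most $dp$ over $\cR_{(1)}$. It has rank zero by Lemma \ref{small}(ii). To the last sum we apply Lemma \ref{small}(i) with $V=E_0(\sigma_1+Y)^d$. The degree condition holds because $\theta_l=O(x^{d-l})$. Thus
\begin{equation}
\label{first}
\rk_I(P_1(\sigma_1))\leq\frac{d^2N}{n_1t_1}.
\end{equation}

Now let $2\leq j\leq k$. As $\sigma_j+Z_j=\sigma_{j-1}$, the first expression in \eqref{T} gives
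\[
P_j(\sigma_j)=P_{j-1}(\sigma_{j-1})-\sum_{l=0}^d\frac{(Z_j-Y_j)^l}{l!}P_{j-1}^{(l)}(\sigma_j+Y_j).
\]
The element $\sigma_j$ and the coefficients of $P_{j-1}$ and $V_{j-1}$ belong to $\cR_{(j)}$. By Lemma \ref{degrees}, we may apply Lemma \ref{small}(i) to the last sum with $V=V_{j-1}(\sigma_j+Y)$. This gives
\[
\rk_I(P_j(\sigma_j))\leq\rk_I(P_{j-1}(\sigma_{j-1}))+\frac{3^{j-1}dt_{j-1}N}{n_jt_j}.
\]
It remains to add these inequalities to \eqref{first} and to note that $\sigma_k=a_0$.
\end{proof}

\section{The Hanson--Petridis inequality with many summands}

We keep the notation $f$, $d$, $Q$ and $\theta$ of Section 3. The following result contains Theorem \ref{main} and tolerates a small proportion of exceptional sums.

\begin{theorem}
\label{general}
Suppose that $\theta\neq0$, and let $c\in\F$. Let $A_1,\dots,A_r$ be non-empty sets of integers, each with pairwise incongruent elements modulo $p$. Assume that $Q(a_1+\dots+a_r)$ is defined and equal to $c$ for all tuples in $A_1\times\dots\times A_r$, except for a proportion of at most $(14d)^{-r}$. Then
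\[
|A_1|\cdots|A_r|\leq(42d)^{r(r+1)}p.
\]
\end{theorem}
\begin{proof}
Put
\[
\eta=(7e)^{-r},\qquad B=3^r/\eta=(21e)^r,\qquad T=7e^2B.
\]
Since $e\leq2d$, the proportion of exceptional tuples is at most $\eta$, and $T\leq(42d)^{r+2}$. It is therefore enough to show that $|A_1|\cdots|A_r|\leq T^{r-1}p$.

Call a summand large if it has more than $T$ elements. Every summand has at most $p$ elements, so we may assume that at least two are large. By averaging, we can fix one element in each of the other summands so that the proportion of exceptional tuples remains at most $\eta$. We add the fixed elements to one of the large summands and rename the large summands $A_0,A_1,\dots,A_k$, where $1\leq k\leq r-1$. With $n_j=|A_j|$, our goal becomes
\begin{equation}
\label{goal}
n_0n_1\cdots n_k\leq T^kp.
\end{equation}

We choose the jet algebras $R_1,\dots,R_k$ successively, by setting
\[
m_1=p-e,\qquad m_j=\max\big(\lceil n_j/2\rceil,\,Bt_{j-1}\big)\quad(2\leq j\leq k).
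\]
Let us check that this is allowed. From $T<n_j\leq p$ we get $n_j\geq7e$, $\lceil n_j/2\rceil\leq p-e$ and \eqref{assume}. Moreover, \eqref{params} and induction give
\[
Bt_{j-1}\leq\frac{7eB\,m_{j-1}}{n_{j-1}}\leq m_{j-1}\leq p-e.
\]

For at least half of the elements $a_0\in A_0$, the proportion of exceptional tuples $(a_1,\dots,a_k)$ is at most $2\eta$. For such $a_0$, the ideal $I$ of Lemma \ref{special} has dimension at most $2\eta N$. We have $n_1>7e^2B$, and $n_jt_j\geq6eBt_{j-1}$ for $j\geq2$. Lemma \ref{special} thus gives
\[
\rk_I(P_k(a_0))\leq N\sum_{j=1}^k\frac{3^{j-1}}{6B}\leq\eta N.
\]
By Lemma \ref{degrees}, we can apply Lemma \ref{count} to $P_k$ with $V=V_k$ and $D=3^kdt_k$. We obtain $n_0/2\leq3^kdt_k/\eta$, and hence
\begin{equation}
\label{last}
n_0\leq eBt_k.
\end{equation}

Suppose that $m_j=\lceil n_j/2\rceil$ for some $j\geq2$. Then $t_j\leq7e$. Since $t_i\leq7e\max(1,Bt_{i-1}/n_i)$ and $n_i>7eB$, all the subsequent $t_i$ are also at most $7e$. Then \eqref{last} gives $n_0\leq T$, although $A_0$ is large. Therefore $m_j=Bt_{j-1}$ for all $j\geq2$, and \eqref{params} yields
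\[
n_1t_1\leq7ep,\qquad n_jt_j\leq7eBt_{j-1}\quad(2\leq j\leq k).
\]
We multiply these inequalities and \eqref{last}. All the $t_j$ cancel, and we are left with
\[
n_0n_1\cdots n_k\leq7e^2B\,(7eB)^{k-1}p\leq T^kp,
\]
which is \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose integer representatives for the elements of the sets $A_i$. A translate of $A_i$ lies in a coset of $\Gamma$, so its elements are pairwise incongruent modulo $p$. The Fermat quotient is constant on each coset of $\Gamma$. Hence Theorem \ref{general} applies with $f(x)=x$ and $Q=q_p$.
\end{proof}

\section{Fermat quotients on short intervals}

Theorems \ref{gaps} and \ref{linear} both follow from the case of Theorem \ref{general} in which the summands are intervals.

\begin{lemma}
\label{interval}
Suppose that $\theta\neq0$, and let $c\in\F$. Let $r$ and $n$ be positive integers with $n>(42d)^{r+1}p^{1/r}$ and $rn\leq p$. Then any $rn$ consecutive integers include more than $\frac12(14d)^{-r}n$ integers $z$ for which $Q(z)$ is defined and different from $c$.
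\end{lemma}
\begin{proof}
Let $a$ be the first of these integers. Take $A_1=\{a,\dots,a+n-1\}$ and $A_i=\{0,\dots,n-1\}$ for $2\leq i\leq r$. Since $n^r>(42d)^{r(r+1)}p$, Theorem \ref{general} shows that there are more than $(14d)^{-r}n^r$ exceptional tuples. An integer is the sum of at most $n^{r-1}$ tuples, so $Q(z)$ is undefined or different from $c$ for more than $(14d)^{-r}n$ integers $z$ in the interval. It is undefined for at most $d$ of them, and $2d<(14d)^{-r}n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gaps}]
The order of $\chi$ is divisible by $p$, so some power of $\chi$ has order exactly $p$. The group $(\mathbb Z/p^m\mathbb Z)^*$ is cyclic, and therefore this power has the form $z\mapsto\exp(2\pi ibq_p(z)/p)$ with $p\nmid b$. Consequently, $\chi(z)=\chi(z')\neq0$ implies $q_p(z)=q_p(z')$, and it suffices to prove both assertions for $q_p$. We use Lemma \ref{interval} with $d=1$ and $Q=q_p$.

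With $r$ and $n$ as in \eqref{rn}, the lemma shows that for each $c\in\F$ the interval contains a $z$ with $p\nmid z$ and $q_p(z)\neq c$. Thus $q_p$ takes at least two values on it.

For the second assertion we may assume that $\varepsilon\leq1$. Take $r=\lceil2/\varepsilon\rceil$ and $n=\lfloor42^{r+1}p^{1/r}\rfloor+1$, so that $rn\leq p^\varepsilon$ for large $p$. The interval contains at least $H/(2rn)$ disjoint blocks of $rn$ consecutive integers. Applying the lemma to each block, we get the assertion with $c(\varepsilon)=14^{-r}/(4r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Suppose that $d\leq p^{\varepsilon^2/20}$, and take $f_i(x)=x+i$ for $1\leq i\leq d$. Their roots are distinct modulo $p$, so $\theta\neq0$. Put $r=\lceil3/\varepsilon\rceil$ and $n=\lfloor(42d)^{r+1}p^{1/r}\rfloor+1$. Then $r+1\leq5/\varepsilon$, and for large $p$ we have
\[
rn\leq2r\cdot42^{r+1}p^{\varepsilon/4+\varepsilon/3}\leq p^\varepsilon.
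\]
By Lemma \ref{interval}, the function $Q$ is not constant on the given interval, contrary to the assumption.
\end{proof}

\section{Conclusion}

We have shown that, for the $p$-th powers modulo $p^2$, the Hanson--Petridis inequality extends to any number of summands at the cost of a constant. This gives bounds of size $p^{o(1)}$ for Hilbert cubes in this group and for runs of equal values of primitive characters modulo $p^m$, $m\geq2$. We close with three questions that the method leaves unanswered.

\begin{problem}
Is it true for every $r$ that $|A_1|\cdots|A_r|=O_r(|G|)$ whenever $A_1+\dots+A_r$ lies in a proper subgroup $G$ of $\F^*$?
\end{problem}

The Fermat quotient behaves like a logarithm. For this reason, the proof of Lemma \ref{special} writes $P_k(a_0)$ as a \emph{sum} of terms, each of small degree in one variable. For the polynomial $x^{|G|}$ the natural analogue is a \emph{product} of such terms, and subadditivity of the rank no longer helps.

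\begin{problem}
Show that $A+B\subseteq\Gamma$ implies $\min(|A|,|B|)\leq p^{o(1)}$.
\end{problem}

Our argument uses a new summand for each reduction of the degree, so with two summands it stops at the exponent $1/2$.

\begin{problem}
Show that on every interval of length $H\geq p^\varepsilon$ the Fermat quotient takes each value $o(H)$ times.
\end{problem}

Here the obstacle is Lemma \ref{count}. The proportion of exceptional tuples that it tolerates is limited by $\dim\cL/N$, which decreases exponentially with the number of summands.

\end{document}
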